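\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cD}{\check{D}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\MT}{\mathrm{MT}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\codim}{codim}

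\begin{document}
\title{Likely intersections for variations of mixed Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every admissible variation of mixed Hodge structures, we prove that the Hodge locus of factorwise positive dimension is either algebraic or dense in the Euclidean topology, and we give a numerical criterion deciding which. We prove that every likely Mumford--Tate subdomain gives a Zariski dense set of special subvarieties of the expected dimension. The Euclidean closure of the union of all such subvarieties is empty, the whole base, or a real hypersurface $|u|=1$. For unipotent variations we describe the entire Hodge locus, including its isolated points. The main tool is the mixed Ax--Schanuel theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Klingler \cite{K} conjectured the Ax--Schanuel theorem for variations of mixed Hodge structures as part of a program to describe the distribution of their Hodge loci. The theorem was proved by Chiu \cite{C} and by Gao--Klingler \cite{GK}, after the pure case of Bakker--Tsimerman \cite{BT}. The program predicts that unlikely intersections with Mumford--Tate subdomains are confined to a proper subvariety, and that likely ones are dense.

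For pure variations, the positive dimensional part of this picture was established by Klingler--Otwinowska \cite{KO} and Baldi--Klingler--Ullmo \cite{BKU}. Density of likely intersections is due to Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU}. For mixed variations, Baldi--Urbanik \cite{BU} proved the geometric Zilber--Pink conjecture. Khelifa \cite{Kh} then proved that likely intersections of a prescribed type are Euclidean dense when the generic Mumford--Tate Lie algebra has no part of weight $-2$. Without this hypothesis he proved an all-or-nothing principle for each type, and Zariski density of the union over all types. He observed that Euclidean density can fail, as it does for the roots of unity in $\Gm$, and asked when it holds.

In this paper we remove the hypothesis on weight $-2$ and determine the Euclidean closure in all cases. We do not prove the Zilber--Pink conjecture: isolated unlikely intersections are treated only for unipotent variations.

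\subsection{Statement of results}\label{statements}
Let $X$ be a smooth irreducible quasiprojective complex variety with universal cover $\pi:\wt X\to X$, and let $\mc H$ be an admissible graded-polarized variation of mixed $\ZZ$-Hodge structures on $X$. We write $\bG$ for the generic Mumford--Tate group, $\bU$ for its unipotent radical, and $\bP$ for the connected algebraic monodromy group. Lie algebras are denoted by the corresponding Gothic letters, and $\bU_2\subset\bU$ is the subgroup with Lie algebra $W_{-2}\mf g$. After a finite \'etale covering, we assume that the monodromy group lies in $\bP(\QQ)\cap\bG(\RR)^+$. Let
\[
\varphi:\wt X\longrightarrow D\subset\cD
\]
be the period mapping. Here $D$ is the connected Mumford--Tate domain, and $\cD$ is the $\bG(\CC)$-orbit containing it. The \emph{Hodge locus} $\HL\subset X$ is the set of points whose Mumford--Tate group is smaller than $\bG$.

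A \emph{subdatum} is a pair $(\bM,D_\bM)$, where $\bM\subset\bG$ is a connected $\QQ$-subgroup containing the Mumford--Tate group $\MT_h$ of some $h\in D$, and $D_\bM=\bM(\RR)^+\bM_u(\CC)h$. We usually denote it by $\bM$ alone, and put
\[
\cD_\bM=\bM(\CC)h,\qquad c(\bM)=\dim\cD-\dim\cD_\bM .
\]
The subdatum is \emph{proper} if $\bM\ne\bG$, and \emph{reduced} if $\bM=\MT_h$ for some $h\in D_\bM$. A \emph{special subvariety of type $\bM$} is the image in $X$ of an irreducible component of $\varphi^{-1}(gD_\bM)$, for some $g\in\bG(\QQ)^+$. It is \emph{transverse} if its codimension is $c(\bM)$.

By a \emph{normal subgroup} we always mean a connected normal $\QQ$-subgroup $\bN$ of $\bG$. Let $\varphi_\bN:\wt X\to\bN(\CC)\backslash\cD$ be the quotient period mapping and $d_\bN$ its generic rank.

\begin{definition}
A subdatum $\bM$ is \textbf{likely} if $d_\bN\ge c(\bM\bN)$ for every normal subgroup $\bN\subset\bP$. It is \textbf{strictly likely} if moreover the inequality is strict whenever $\bN\ne\bP$.

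An irreducible subvariety $Z\subset X$ is \textbf{factorwise positive} if $\varphi_\bN$ is nonconstant on the components of $\pi^{-1}(Z)$ for every normal subgroup $\bN\subsetneq\bP$. We write $\HL_{\rm pos}$ for the union of the proper factorwise positive special subvarieties.
\end{definition}

\begin{thm}\label{dichotomy}
If there is a proper strictly likely subdatum, then $\HL_{\rm pos}$ is dense in $X$ for the Euclidean topology. Otherwise $\HL_{\rm pos}$ is a finite union of proper special subvarieties.
\end{thm}

\begin{thm}\label{likely}
Let $\bM$ be a proper subdatum.
\begin{enumerate}
\item The following are equivalent: $\bM$ is likely; there is a transverse special subvariety of type $\bM$; such subvarieties are Zariski dense in $X$.
\item Suppose that $\bM$ is reduced. Consider the factorwise positive special subvarieties whose generic Mumford--Tate datum is a $\bG(\QQ)^+$-conjugate of $(\bM,D_\bM)$. They are Zariski dense in $X$ if and only if $\bM$ is strictly likely.
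\end{enumerate}
\end{thm}

Let $\HL_{\rm tr}$ be the union of all proper transverse special subvarieties. Let $\mc U\subset\mc O(X)^\times$ be the group of units whose Kummer variation belongs to the Tannakian category generated by $\mc H_\QQ$. Let $\rho$ be the dimension of the $\QQ$-span of the functions $\log|u|$, $u\in\mc U$. Put
\[
T=\begin{cases}
\varnothing&\text{if every element of $\mc U$ is constant,}\\
\{|u|=1\}&\text{if $u\in\mc U$ is nonconstant and $\rho=1$,}\\
X&\text{if $\mc U$ has a nonconstant element and $\rho\ge2$.}
\end{cases}
\]

\begin{thm}\label{closure}
If some proper likely subdatum contains $\bU_2$, then $\HL_{\rm tr}$ is Euclidean dense in $X$. Otherwise its Euclidean closure is $T$.
\end{thm}

\begin{remark}
Khelifa \cite[\S1]{Kh} asked whether a nonempty transverse locus is Euclidean dense whenever $h^{-1,-1}(\mf g)\ne1$. The answer is no. On $X=\Gm$, take the sum of the Kummer variations of the coordinate $t$ and of the constant $a=(3+4i)/5$. Then $h^{-1,-1}(\mf g)=2$, and $\HL=\{t: t^k\in a^\ZZ\text{ for some }k>0\}$ lies in the unit circle. Theorem \ref{closure} shows that the relevant invariant is $\rho$. (In \cite{Kh}, transversality is measured on the period image. The two notions agree on a dense Zariski open subset of $X$, and everywhere in this example.)
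\end{remark}

Recall from \cite{BKU} that a pure variation has \emph{level at least $3$} if every $\QQ$-simple factor of its monodromy Lie algebra has a nonzero component of type $(k,-k)$ with $k\ge3$.

\begin{cor}\label{level}
If $\Gr^W\mc H$ has finite monodromy or level at least $3$, then $\HL_{\rm pos}$ is a finite union of proper special subvarieties.
\end{cor}

In level at least $3$ this was proved in \cite{Kh} under two further hypotheses: one on the monodromy, and one on weight $-2$ or on the boundary of $X$.

Our last result concerns the whole Hodge locus. It applies in particular to variations of iterated integrals.

\begin{thm}\label{unipotent}
Suppose that $\bP$ is unipotent. There is a morphism $a:X\to\mc A$ to an abelian variety, with image in no proper algebraic subgroup, such that
\[
\HL=\bigcup_{u\in\mc U\setminus\CC^\times}u^{-1}(\mu_\infty)\ \cup\ \bigcup_{\mc A'\subsetneq\mc A}a^{-1}(\mc A'),
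\]
where $\mc A'$ runs over the proper algebraic subgroups. If $X$ dominates a nonzero quotient of $\mc A$, then $\HL$ is Euclidean dense. If $\mc A=0$, which holds for Hodge--Tate variations, then the closure of $\HL$ is $T$.

In the remaining case, the abelian Zilber--Pink conjecture implies that the second union is a proper Zariski closed set. Consequently $\HL$ is algebraic if and only if $\HL_{\rm tr}=\varnothing$.
\end{thm}

A proof of the abelian Zilber--Pink conjecture over $\overline\QQ$ is given in the preprint \cite{OAI}, and Barroero--Dill \cite{BD} reduced the complex case to that one. We use it only for the last paragraph of Theorem \ref{unipotent}.

\subsection{Ideas of proof}
By Ax--Schanuel, a complex translate of a likely $\cD_\bM$ through a very general point meets the period image properly (Section \ref{sAS}). This step follows \cite{ES,KU,Kh}, and goes back to the work of Andr\'e--Corvaja--Zannier \cite{ACZ} and Gao \cite{G} on Betti maps. In the pure case one then approximates the translate by a rational one. In the mixed case the translate involves an element of $\bU_2(\CC)$, which cannot be approximated in this way.

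We therefore proceed in two steps. A local perturbation produces special subvarieties $Z'$ of type $\bM\bU_2$. Griffiths transversality (Section \ref{sGT}) shows that the remaining equations on $Z'$ say that certain algebraic units are roots of unity. These units define a dominant morphism to a torus. The equations thus have a Zariski dense set of solutions in $Z'$, although possibly none near the starting point (Section \ref{sdense}).

Factorwise positivity consists of infinitely many conditions, since a mixed group may have infinitely many normal subgroups. We replace it by a condition on analytic germs, called freeness, which is open in families. Freeness survives the perturbations above. It also passes to the general leaf in a Zariski closure of leaves, and this gives the finiteness statement (Section \ref{satyp}). The theorems are proved in Sections \ref{sproof} and \ref{sclosure}. The standard facts that we use are listed as (A1)--(A4) in Appendix \ref{app}.

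\section{Consequences of Ax--Schanuel}\label{sAS}

For an irreducible subvariety $Y\subset X$ and a component $\wt Y$ of $\pi^{-1}(Y)$, let $\bG_Y$ and $\bP_Y$ be the generic Mumford--Tate group and the connected algebraic monodromy group of $Y^{sm}$. By (A2), $\varphi(\wt Y)$ lies in one $\bP_Y(\CC)$-orbit. We use the following form of \cite[Theorem 1.2]{C} and \cite{GK}, obtained by applying the Ax--Schanuel theorem to $Y^{sm}$.

\begin{thm}[Ax--Schanuel]\label{AS}
Let $A\subset\wt X$ be an irreducible analytic germ, and let $Y$ be the Zariski closure of $\pi(A)$. Then the Zariski closure of $\varphi(A)$ has codimension at most $\dim Y-\dim A$ in the $\bP_Y(\CC)$-orbit containing it.
\end{thm}

Let $\bM$ be a subdatum, $\bN$ a normal subgroup, $\gamma\in\bG(\CC)$, and $h\in\gamma\cD_\bM$. The set $\gamma\cD_\bM\cap\bN(\CC)h$ is a fiber of an equivariant map of homogeneous spaces under $\gamma\bM(\CC)\gamma^{-1}$. It is therefore equidimensional, and
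\begin{equation}\label{fiber}
\codim_{\bN(\CC)h}\bigl(\gamma\cD_\bM\cap\bN(\CC)h\bigr)=c(\bM)-c(\bM\bN).
\end{equation}

Call $x\in\wt X$ \emph{very general} if it is Hodge generic and every $\varphi_\bN$ has rank $d_\bN$ at $x$. There are countably many $\bN$, so such points are dense.

\begin{lemma}\label{proper}
Let $\bM$ be likely, $x$ very general, and $\gamma\in\bG(\CC)$ with $h:=\varphi(x)\in\gamma\cD_\bM$. Then every irreducible component $A$ of the germ of $\varphi^{-1}(\gamma\cD_\bM)$ at $x$ has codimension $c(\bM)$.

If $\bM$ is strictly likely, then the Zariski closure $Y$ of $\pi(A)$ satisfies $\bP_Y=\bP$, and $\varphi(A)$ is Zariski dense in a component of $\gamma\cD_\bM\cap\bP(\CC)h$.
\end{lemma}

\begin{proof}
Since $Y$ contains a Hodge generic point, $\bN:=\bP_Y$ is normal in $\bG$. The component $\wt Y\supset A$ lies in the fiber of $\varphi_\bN$ through $x$, so $\dim Y\le\dim X-d_\bN$. Also $\dim A\ge\dim X-c(\bM)$. Let $k$ be the codimension of the Zariski closure of $\varphi(A)$ in $\bN(\CC)h$. By \eqref{fiber} and Theorem \ref{AS},
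\[
c(\bM)-c(\bM\bN)\le k\le\dim Y-\dim A\le c(\bM)-d_\bN .
\]
As $\bM$ is likely, all these inequalities are equalities. In particular $\codim A=c(\bM)$ and $d_\bN=c(\bM\bN)$. If $\bM$ is strictly likely, this forces $\bN=\bP$, and the first equality gives the last assertion.
\end{proof}

The radical of $\bP$ is unipotent, so $\bP^{ab}=\bP/[\bP,\bP]$ is a vector group. Hence $\alpha:=\varphi_{[\bP,\bP]}$ takes values in a $\bP^{ab}(\CC)$-orbit $E$, which is an affine space. The monodromy acts on $\alpha$ by translations. Let $\bN_1,\dots,\bN_s\subset\bP$ be the finitely many normal subgroups for which $\bP/\bN_i$ is semisimple and almost $\QQ$-simple.

\begin{definition}
An irreducible analytic germ or subset $A\subset\wt X$ is \textbf{free} if $\alpha(A)$ affinely spans $E$ and each $\varphi_{\bN_i}$ is nonconstant on $A$.
\end{definition}

\begin{lemma}\label{free}
If $A$ is free, then $\varphi_\bN$ is nonconstant on $A$ for every normal subgroup $\bN\subsetneq\bP$. An irreducible subvariety $Y\subset X$ is factorwise positive if and only if $\wt Y$ is free.
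\end{lemma}

\begin{proof}
For the first assertion we may take $\bN$ maximal. The radical of $\bP/\bN$ and its derived subgroup are stable under $\bG$. So either $\bN$ is one of the $\bN_i$, or $\bN\supset[\bP,\bP]$. In the second case $\varphi_\bN$ is the composition of $\alpha$ with an affine surjection. The target has positive dimension, because $\varphi_\bN$ is nonconstant on $\wt X$ by (A2). In both cases $\varphi_\bN$ is nonconstant on $A$.

Now let $Y$ be factorwise positive. The image of $\bP_Y$ in $\bP^{ab}$ is stable under $\bG_Y$ and under $\bP$, hence under $\bG=\bG_Y\bP$. Thus $\bN=\bP_Y[\bP,\bP]$ is normal. As $\varphi_\bN$ is constant on $\wt Y$, we get $\bN=\bP$. The monodromy translations of $Y^{sm}$ therefore span $\bP^{ab}$. They preserve $\alpha(\wt Y)$, so this set spans $E$.
\end{proof}

\begin{lemma}\label{generate}
If $\bM$ is strictly likely, then $\bM\bP=\bG$, and $(\bM\cap\bP)^\circ$ is contained in no normal subgroup $\bN\subsetneq\bP$.
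\end{lemma}

\begin{proof}
We have $c(\bM\bP)\le d_\bP=0$, so $\bM\bP=\bG$ by (A1). Suppose that $\mf m\cap\mf p\subset\mf n\subsetneq\mf p$. At a point of $D_\bM$, the map $\mf p/\mf n\to\mf g/(\mf m+\mf n)$ is then an isomorphism of mixed Hodge structures. Hence
\[
c(\bM\bN)=\dim (\mf p/\mf n)_\CC/F^0 .
\]
The right side is the common dimension of the $\bP(\CC)$-orbits in $\bN(\CC)\backslash\cD$. One of them contains the image of $\varphi_\bN$. So $c(\bM\bN)\ge d_\bN$, a contradiction.
\end{proof}

\begin{lemma}\label{properfree}
If $\bM$ is strictly likely, then the germs $A$ in Lemma \ref{proper} are free.
\end{lemma}

\begin{proof}
The components of the fibers of $\varphi_{\bN_i}$ have algebraic images in $X$. If $\varphi_{\bN_i}$ were constant on $A$, it would be constant on $\wt Y$, contrary to $\bP_Y=\bP$.

The group $(\bM\cap\bP)^\circ[\bP,\bP]$ is normalized by $\bM$ and by $\bP$. By Lemma \ref{generate} it equals $\bP$. So $\gamma(\bM\cap\bP)^\circ(\CC)\gamma^{-1}$ acts transitively on $E$. This group preserves each component of $\gamma\cD_\bM\cap\bP(\CC)h$. By Lemma \ref{proper}, $\alpha(A)$ is Zariski dense in $E$.
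\end{proof}

\section{Perturbation and Griffiths transversality}\label{sGT}

\begin{lemma}\label{perturb}
Let $\gamma\in\bG(\CC)$ and $x\in\varphi^{-1}(\gamma\cD_\bM)$. Suppose that all components of this set through $x$ have codimension $c(\bM)$. Then $x$ has arbitrarily small neighborhoods $B$ with the following property. For all $\gamma'$ close to $\gamma$, the set
\[
S_{\gamma'}=B\cap\varphi^{-1}(\gamma'\cD_\bM)
\]
is nonempty of pure codimension $c(\bM)$. If the components of $S_\gamma$ through $x$ are free, so are all components of $S_{\gamma'}$. If $\varphi(x)\in\gamma D_\bM$, then $\varphi(S_{\gamma'})\subset\gamma'D_\bM$.
\end{lemma}

\begin{proof}
Put $c=c(\bM)$ and $e=\dim X-c$. Near $\gamma^{-1}\varphi(x)$, write $\cD_\bM=f^{-1}(0)$ for a submersion $f$ to $\CC^c$, and put $f_{\gamma'}=f\circ\gamma'^{-1}\circ\varphi$. The last assertion holds because $D_\bM$ is open in $\cD_\bM$.

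Choose a local holomorphic map $y$ to $\CC^e$ such that $x$ is an isolated zero of $(f_\gamma,y)$. Let $B$ be the intersection of a small ball with $y^{-1}(\Delta)$, for a much smaller polydisc $\Delta$. We may assume that all components of $S_\gamma$ pass through $x$. By Rouch\'e's theorem, $y:S_{\gamma'}\to\Delta$ is finite and surjective for $\gamma'$ near $\gamma$. Every component has dimension at least $e$, so it has dimension $e$ and maps onto $\Delta$.

Suppose that $\gamma_k\to\gamma$ and that $S_{\gamma_k}$ has a component $A_k$ which is not free. After passing to a subsequence, there are two cases. Either one fixed $\varphi_{\bN_i}$ is constant on every $A_k$, or $\lambda_k\circ\alpha$ is constant on $A_k$ for linear forms $\lambda_k\to\lambda\ne0$. We may assume that the constant values converge. Taking limits of points of $A_k$ above each point of $\Delta$, we find that a level set of $\varphi_{\bN_i}$ or of $\lambda\circ\alpha$ in $S_\gamma$ maps onto $\Delta$. This level set contains a component of $S_\gamma$, which is then not free.
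\end{proof}

\begin{lemma}\label{types}
Suppose that $\varphi^{-1}(\gamma\cD_\bM)$ has a component of codimension $c(\bM)$ for some $\gamma\in\bG(\CC)$. Then $\bM$ is likely.

If $\bM$ is likely, then $W_{-3}\mf g\subset\mf m$, the Hodge structure $\Gr^W_{-2}(\mf g/\mf m)$ has type $(-1,-1)$, and $\Gr^W_{-1}(\mf g/\mf m)$ has type $\{(-1,0),(0,-1)\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{proper}, the first hypothesis also holds when $\bM$ is likely, so we assume it throughout. The set $\{(x,\gamma):\gamma^{-1}\varphi(x)\in\cD_\bM\}$ is a manifold, because $(x,\gamma)\mapsto\gamma^{-1}\varphi(x)$ is a submersion. By Lemma \ref{perturb}, its image in $\bG(\CC)$ has an interior point. Sard's theorem gives a pair $(x,\gamma)$ in it such that
\begin{equation}\label{transv}
d\varphi(T_x\wt X)+T_{\varphi(x)}(\gamma\cD_\bM)=T_{\varphi(x)}\cD .
\end{equation}
Projecting to $\bN(\CC)\backslash\cD$ gives $d_\bN\ge c(\bM\bN)$ for every normal subgroup $\bN$.

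By Griffiths transversality, the first summand in \eqref{transv} lies in $F^{-1}\mf g_\CC/F^0\mf g_\CC$. Translating by an element of $\bM(\CC)\gamma^{-1}$, we obtain $\mf g_\CC=\mf m_\CC+F^{-1}\mf g_\CC$ at a point of $D_\bM$. All Hodge types $(p,q)$ of $\mf g/\mf m$ thus have $p\ge-1$. By Hodge symmetry $q\ge-1$, and the remaining assertions follow.
\end{proof}

\section{Density of likely intersections}\label{sdense}

\begin{prop}\label{approx}
Let $\bM$ be likely and let $B\subset\wt X$ be open and nonempty. There are $g\in\bG(\QQ)^+$ and $w\in\bU_2(\CC)$ such that $\varphi^{-1}(gwD_\bM)$ has a component of codimension $c(\bM)$ which meets $B$. It can be chosen free if $\bM$ is strictly likely.

In particular, if $\bM\supset\bU_2$, then the transverse special subvarieties of type $\bM$ are Euclidean dense. If $\bM$ is also strictly likely, so are the factorwise positive ones.
\end{prop}

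\begin{proof}
Choose a very general $x\in B$. By (A3), $\varphi(x)\in g_0wD_\bM$ with $g_0\in\bG(\RR)^+$ and $w\in\bU_2(\CC)$. By Lemmas \ref{proper} and \ref{properfree}, we can apply Lemma \ref{perturb} to $\gamma=g_0w$. Take $\gamma'=gw$ with $g\in\bG(\QQ)^+$ close to $g_0$. If $\bM\supset\bU_2$, then $wD_\bM=D_\bM$.
\end{proof}

We now deal with the element $w$.

\begin{lemma}\label{kummer}
Let $\bM$ be reduced and likely. Put $\bM'=\bM\bU_2$, $V=W_{-2}\mf g/W_{-2}\mf m$, and $r=\dim V$. Then $r=c(\bM)-c(\bM')$, and there is a holomorphic map $\psi:D_{\bM'}\to V_\CC$ with the following properties.
\begin{enumerate}
\item If $w\in\bU_2(\CC)$ has image $\bar w\in V_\CC$, then $\psi^{-1}(\bar w)=wD_\bM$.
\item Fix a basis of $V$. Let $Y\subset X$ be an irreducible subvariety with $\varphi(\wt Y)\subset D_{\bM'}$. For some integer $k>0$, the map $\exp(2\pi ik\,\psi\circ\varphi)$ descends to an algebraic morphism from a finite \'etale cover of $Y^{sm}$ to $\Gm^r$. If $\bM'=\bG$ and $Y=X$, no cover is needed, and the coordinates of this morphism lie in $\mc U$.
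\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $r>0$. Choose $h\in D_\bM$ with $\bM=\MT_h$. By Lemma \ref{types}, $V\simeq\QQ(1)^r$ at $h$. So $\bM$ acts on $V$ by scalars. Since $V=\mf m'/\mf m$ and $F^0V_\CC=0$, we have $r=c(\bM)-c(\bM')$.

As $[W_{-2}\mf g,W_{-2}\mf g]\subset W_{-3}\mf g\subset\mf m$, there is a homomorphism $\bU_2\to V$ with kernel $\bM\cap\bU_2$. Hence $\bM'$ acts affinely on $V$, with $\bU_2$ acting by translations and $\bM$ by scalars. Regard this action as a linear representation on $V\oplus\QQ$. Each point of $D_{\bM'}=\bU_2(\CC)D_\bM$ makes $V\oplus\QQ$ an extension of $\QQ(0)$ by $\QQ(1)^r$. Define $\psi$ by $F^0=\CC\cdot(\psi,1)$. Then $\psi(h)=0$, and equivariance gives (1). Assertion (2) is (A4) for this representation.
\end{proof}

\begin{prop}\label{dense}
If $\bM$ is likely, then the transverse special subvarieties of type $\bM$ are Zariski dense in $X$. If $\bM$ is strictly likely, so are the factorwise positive ones.
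\end{prop}

\begin{proof}
By (A1) we may assume that $\bM$ is reduced. Let $X_0\subsetneq X$ be Zariski closed. Apply Proposition \ref{approx} to an open set disjoint from $\pi^{-1}(X_0)$, and replace $\bM$ by its conjugate under $g$. We obtain $w\in\bU_2(\CC)$ and a component $A$ of $\varphi^{-1}(wD_\bM)$ of codimension $c(\bM)$, with $\pi(A)\not\subset X_0$.

Let $\wt Z'\supset A$ be a component of $\varphi^{-1}(D_{\bM'})$. Its image $Z'$ is an algebraic subvariety of codimension at most $c(\bM')$, and is not contained in $X_0$. The set $A$ is a component of a fiber of $\psi\circ\varphi:\wt Z'\to V_\CC$, and has codimension at least $r$ in $\wt Z'$. Therefore $\codim Z'=c(\bM')$, and $\psi\circ\varphi$ has generic rank $r$ on $\wt Z'$.

The morphism to $\Gm^r$ given by Lemma \ref{kummer} is thus dominant. The image of the open set on which it is smooth is Zariski open, so it meets the compact torus. Hence $\psi\circ\varphi$ is a submersion at some smooth point of $\wt Z'$ where its value lies in $V_\RR$. Near this point,
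\[
R=\wt Z'\cap(\psi\circ\varphi)^{-1}(V_\RR)
\]
is an open subset of $\RR^r\times\CC^e$ in suitable holomorphic coordinates. So no proper analytic subset contains a nonempty relatively open piece of $R$ near this point.

Let $\Omega\subset\wt Z'$ be obtained by removing the singular points, the critical points of $\psi\circ\varphi$, the other components of $\varphi^{-1}(D_{\bM'})$, and $\pi^{-1}(X_0)$. It is a connected manifold which meets $R$.

Suppose for the moment that $\bM$ is strictly likely, so that $A$ is free. Consider the points of $\Omega$ at which the fiber germ of $\psi\circ\varphi$ is not free. They form a closed analytic subset. Indeed, the condition says that the fiberwise derivatives of $\alpha$ of all positive orders fail to span, or that all those of some $\varphi_{\bN_i}$ vanish. This subset is proper, by Lemma \ref{perturb} at a general point of $A$. We remove it from $\Omega$ as well.

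In both cases $\Omega\cap R$ is nonempty. It contains a point $z$ with $\psi(\varphi(z))\in V_\QQ$, since $V_\QQ$ is dense in $V_\RR$. Lift this value to $w'\in\bU_2(\QQ)$. The component of $\varphi^{-1}(w'D_\bM)$ through $z$ has codimension $c(\bM')+r=c(\bM)$, and is free in the strictly likely case. Its image is not contained in $X_0$. We conclude by Lemma \ref{free}.
\end{proof}

\section{Unlikely intersections}\label{satyp}

The next proposition is a form of the geometric Zilber--Pink theorem of Baldi--Urbanik \cite{BU}. We give a direct proof of the form we need. Like theirs, it works with the leaves of an algebraic foliation.

\begin{prop}\label{atyp}
There is a finite union $\Sigma$ of proper factorwise positive special subvarieties with the following property. If $Z\subset X$ is irreducible and factorwise positive, $\varphi(\wt Z)\subset D_\bM$ for a subdatum $\bM$, and $\codim Z<c(\bM)$, then $Z\subset\Sigma$.
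\end{prop}

\begin{proof}
Given such a $Z$ and $h\in\varphi(\wt Z)$, put
\[
e=\dim Z,\quad l=\dim\bP_Z,\quad\delta=\dim\bP_Z(\CC)h,\quad\delta_0=\dim\bP(\CC)h.
\]
By (A2) we have $\bM\bP=\bG$. Since $\bP_Z\subset\bM\cap\bP$, formula \eqref{fiber} gives
\begin{equation}\label{excess}
\dim X-e<c(\bM)\le\delta_0-\delta .
\end{equation}
There are finitely many triples $(e,l,\delta)$, so we fix one.

The flat bundles attached to $\mc H$ and to $\mf p\subset\mathrm{End}(\mc H)$ are algebraic, and so is the Hodge filtration $F$. Let $\mc B\to X$ be the algebraic bundle of triples $(x,\mf l,y)$, where $\mf l\subset\mf p_{\CC,x}$ is a subspace of dimension $l$ and $y$ is a filtration of $\mc H_{\CC,x}$ of the same type as $F_x$. The flat connection defines an algebraic foliation $\mc F$ of $\mc B$, whose leaves are \'etale over $X$.

Let $I\subset\mc B$ be the set of triples satisfying two conditions:
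\begin{itemize}
\item $\mf l$ is a Lie subalgebra spanned by nilpotent endomorphisms;
\item if $L$ is the connected algebraic group with Lie algebra $\mf l$, then $F_x\in Ly$ and $\dim Ly=\delta$.
\end{itemize}
The group $L$ exists, and is a product of at most $2l$ one-parameter unipotent subgroups \cite[2.2, 7.7]{Bor}. Hence $I$ is constructible.

Each $Z$ gives an $e$-dimensional germ in $I$ tangent to $\mc F$. To define it, take a smooth point $z\in Z$, and transport the pair $(\mf p_{Z,\CC},F_z)$ flatly along $Z$ near $z$. The algebra $\mf p_{Z,\CC}$ is spanned by nilpotent elements, because the radical of $\bP_Z$ is unipotent.

Let $\mc C$ be an irreducible component of the Zariski closure of the union of these germs. The germs contained in $\mc C$ are Zariski dense in it. Let $Y_0$ be the Zariski closure of the image of $\mc C$ in $X$. We claim that $Y_0$ has no Hodge generic point.

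Choose a smooth dense Zariski open set $\mc C^\circ\subset\mc C\cap I$ on which $\mc F\cap T\mc C$ has constant rank. This distribution is involutive. One of our germs meets $\mc C^\circ$, and near a point of the intersection it lies in a leaf. So the leaves have dimension at least $e$, and at least one leaf germ is free when regarded as a germ in $\wt X$. As in the proof of Proposition \ref{dense}, the points whose leaf germ is not free form a closed analytic subset of the connected manifold $\mc C^\circ$. We have just seen that this subset is proper.

Suppose that the claim fails. Then the points of $\mc C^\circ$ above $\HL$ form a countable union of proper analytic subsets. So there is a free leaf germ $A\subset\wt X$ through a Hodge generic point. Let $Y$ be the Zariski closure of $\pi(A)$. The group $\bP_Y$ is normal and $\varphi_{\bP_Y}$ is constant on $A$, so $\bP_Y=\bP$ by Lemma \ref{free}. The pair $(\mf l,y)$ is constant along the leaf, so $\varphi(A)$ lies in an algebraic orbit of dimension $\delta$. Theorem \ref{AS} gives
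\[
\delta_0-\delta\le\dim Y-\dim A\le\dim X-e,
\]
contradicting \eqref{excess}. This proves the claim.

Thus $Y_0$ lies in a proper special subvariety. The latter is factorwise positive, since it contains some $Z$. Every $Z$ lies in one of the finitely many $Y_0$, and the proposition follows.
\end{proof}

\section{Proofs of Theorems \ref{dichotomy} and \ref{likely}}\label{sproof}

\begin{lemma}\label{necessary}
Let $Z\not\subset\Sigma$ be irreducible and factorwise positive, with $\varphi(\wt Z)\subset D_\bM$. Then $\bM$ is strictly likely.
\end{lemma}

\begin{proof}
By (A2), $c(\bM\bP)=0$. Let $\bN\subsetneq\bP$ be a normal subgroup. Choose $z\in\wt Z$ such that every component of $\varphi^{-1}(D_{\bM\bN})$ through $z$ contains $\wt Z$. The fiber of $\varphi_\bN$ through $z$ has an irreducible germ at $z$ of codimension at most $d_\bN$. This germ lies in one of those components, say $\wt Z_1$.

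The map $\varphi_\bN$ is nonconstant on $\wt Z_1\supset\wt Z$, so $\codim\wt Z_1<d_\bN$. The image $Z_1$ is factorwise positive and is not contained in $\Sigma$. By Proposition \ref{atyp}, $c(\bM\bN)\le\codim Z_1<d_\bN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{likely}]
Part (1) follows from Lemma \ref{types} and Proposition \ref{dense}. In part (2), necessity is Lemma \ref{necessary}.

Conversely, let $\bM$ be reduced and strictly likely. By Proposition \ref{dense}, the factorwise positive transverse special subvarieties $Z\not\subset\Sigma$ of type $\bM$ are Zariski dense. Fix one, and conjugate $\bM$ so that $\varphi(\wt Z)\subset D_\bM$. If $\bG_Z\ne\bM$, then $c(\bG_Z)>c(\bM)=\codim Z$ by (A1). This contradicts Proposition \ref{atyp}.
\end{proof}

\begin{lemma}\label{nottoric}
If $\bM$ is proper, reduced and strictly likely, then $\bM\bU_2$ is proper and strictly likely.
\end{lemma}

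\begin{proof}
Enlarging $\bM$ does not increase any $c(\bM\bN)$, so $\bM\bU_2$ is strictly likely. Suppose that $\bM\bU_2=\bG$. By the proof of Lemma \ref{kummer}, $\bG$ acts transitively on $V\ne0$ by translations and scalars, and $\bM$ is the stabilizer of $0$. The group $\bP$ has no nontrivial characters, so it acts by translations. Hence $\bM\cap\bP$ is the kernel of its action, and is normal in $\bG$. Lemma \ref{generate} gives $\bP\subset\bM$ and $\bM=\bM\bP=\bG$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If there is a proper strictly likely subdatum, we may take it reduced by (A1). By Lemma \ref{nottoric} there is then one containing $\bU_2$, and Proposition \ref{approx} gives Euclidean density. If there is none, then $\HL_{\rm pos}=\Sigma$ by Lemma \ref{necessary}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{level}]
Otherwise there is a proper strictly likely $\bM\supset\bU_2$.

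Suppose first that $\bM\bU\ne\bG$. Then we may assume $\bM\supset\bU$. Let $\bar{\mf p}=\mf p/(\mf p\cap\mf u)$, which is the monodromy Lie algebra of $\Gr^W\mc H$, and let $\bar{\mf m}$ be the image of $\mf m\cap\mf p$ in it. Since $\bM\bP=\bG$, we have $\bar{\mf p}/\bar{\mf m}\simeq\mf g/\mf m\ne0$. In particular $\Gr^W\mc H$ has infinite monodromy. By the proof of Lemma \ref{types}, $\bar{\mf m}_\CC$ contains all components of $\bar{\mf p}_\CC$ of type $(k,-k)$ with $|k|\ge2$. By \cite[\S7]{BKU}, a monodromy algebra of level at least $3$ has no proper Hodge--Lie $\QQ$-subalgebra with this property.

So $\bM\bU=\bG$. Then $\bG$ acts affinely on $V=\mf u/(\mf m\cap\mf u)\ne0$, and $\bM$ is the stabilizer of $0$. By Lemma \ref{types}, $V$ has type $\{(-1,0),(0,-1)\}$. The types $(k,-k)$ of $\mathrm{End}(V)$ have $|k|\le1$, so the hypothesis forces $\bar{\mf p}$ to act trivially on $V$. Thus $\bP$ acts by translations. This is impossible, as in Lemma \ref{nottoric}.
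\end{proof}

\section{Proofs of Theorems \ref{closure} and \ref{unipotent}}\label{sclosure}

Let $K\subset X$ be the union of the sets $u^{-1}(\mu_\infty)$ over the nonconstant $u\in\mc U$.

\begin{lemma}\label{units}
We have $K\subset\HL_{\rm tr}$, and the Euclidean closure of $K$ is $T$.
\end{lemma}

\begin{proof}
Let $u\in\mc U$ be nonconstant. Its Kummer variation defines a transitive affine action of $\bG$ on $\QQ(1)$. On a lift of a component of $\{u=\zeta\}$, with $\zeta\in\mu_\infty$, the extension has a constant rational splitting. So the Mumford--Tate groups there fix a rational point. The connected stabilizer $\bM$ of this point satisfies $\mf g/\mf m\simeq\QQ(1)$, whence $c(\bM)=1$. The component is therefore a transverse special divisor.

A nonconstant holomorphic function is open, so $u^{-1}(\mu_\infty)$ is dense in $\{|u|=1\}$. If $\rho=1$, this set is the same for all nonconstant $u\in\mc U$.

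Let $\rho\ge2$, and choose $v\in\mc U$ with $\log|v|\notin\QQ\log|u|$. Suppose that $\log|v|=\lambda\log|u|$ on an open set, with $\lambda\in\RR$. Then this holds on $X$, and $dv/v=\lambda\,du/u$. Taking residues at a zero or pole of $u$ on a smooth compactification gives $\lambda\in\QQ$, a contradiction. Hence $\log|v|/\log|u|$ is nowhere locally constant on $\{|u|\ne1\}$. It takes infinitely many rational values $p/q$ on every nonempty open subset. For all but at most one ratio $p/q$, the unit $v^qu^{-p}\in\mc U$ is nonconstant. So the closure of $K$ is $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
The first assertion is Proposition \ref{approx}. Suppose that no proper likely subdatum contains $\bU_2$. Let $Z$ be a proper transverse special subvariety, arising from a component of $\varphi^{-1}(D_\bM)$ with $\bM$ reduced. By Lemma \ref{types}, $\bM$ is likely. So is $\bM\bU_2$, which must therefore equal $\bG$.

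Lemma \ref{kummer} gives units $u_1,\dots,u_r\in\mc U$, with $r=c(\bM)>0$, which are equal to $1$ on $Z$. They are nonconstant, since $\psi\circ\varphi$ has a fiber component of codimension $r$. Thus $Z\subset K$, and we conclude by Lemma \ref{units}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unipotent}]
Here $\bP\subset\bU$. Let $V_1$ be the largest quotient of $\Gr^W_{-1}\mf g$ of type $\{(-1,0),(0,-1)\}$. It is a constant polarizable Hodge structure. A Levi subgroup of $\bG$ determines an affine action of $\bG$ on $V_1$, in which $\bU$ acts transitively by translations. By (A4), the resulting extension of $\QQ(0)$ by $V_1$ gives a morphism $a:X\to\mc A$, with $H_1(\mc A,\QQ)=V_1$.

A quotient $\mc A\to\mc A_V$ corresponds to a quotient $V$ of $V_1$. The image of $a(x)$ in $\mc A_V$ is torsion if and only if the Mumford--Tate group at $x$ fixes a rational point of the affine space $V$. For $V\ne0$ the group $\bG$ fixes no point. So $a(X)$ lies in no proper algebraic subgroup, and the right side of the asserted formula is contained in $\HL$.

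Conversely, let $x\in\HL$ have Mumford--Tate group $\bM$. By (A2), $\bM\bP=\bG$. Hence $\bM\bU=\bG$ and $\bM\cap\bU\ne\bU$. As $\bU$ is unipotent, the subgroup $(\bM\cap\bU)[\bU,\bU]$ is proper. It is normalized by $\bM$ and $\bU$, so by $\bG$. Let $V$ be an irreducible quotient of the $\bG$-module $\bU/(\bM\cap\bU)[\bU,\bU]$. It is a constant pure Hodge structure of negative weight. The group $\bG$ acts affinely on $V$, with $\bM$ fixing $0$. Since $\bM\bP=\bG$, the group $\bP$ acts transitively by translations.

The period mapping of the corresponding extension is a map $\wt X\to V_\CC/F^0$ whose monodromy translations span $V$. By Griffiths transversality its derivative lies in $F^{-1}/F^0$. Hence $V_\CC=F^{-1}$. So either $V=\QQ(1)$, or $V$ has type $\{(-1,0),(0,-1)\}$.

In the first case, the extension is the Kummer variation of a nonconstant unit and splits at $x$. Thus $x\in K$. In the second case $V$ is a quotient of $V_1$. The two affine actions on $V$ agree on $\bU$, so they differ by a class in $H^1(\bG/\bU,V)=0$. Hence $\bM$ fixes a rational point for the first action too, and $a(x)$ lies in a proper subgroup. This proves the formula.

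If $X$ dominates a nonzero quotient of $\mc A$, then the preimage of the torsion points of that quotient is Euclidean dense. If $\mc A=0$, then $\HL=K$ and Lemma \ref{units} applies. For Hodge--Tate variations $\Gr^W_{-1}\mf g=0$, so $\mc A=0$.

In the remaining case, let $Y$ be the Zariski closure of $a(X)$. Call a subvariety of $Y$ atypical if it is a component of $Y\cap S$ of dimension greater than $\dim Y-\codim S$, for some torsion coset $S\subset\mc A$. The abelian Zilber--Pink conjecture says that there are finitely many maximal atypical subvarieties. Each proper torsion coset $S$ is a fiber of a quotient map $\mc A\to\mc A_V$ with $V\neq0$, and this map is not dominant on $Y$. By the fiber dimension theorem, every component of $Y\cap S$ is atypical. So the union of the sets $Y\cap S$ is a proper Zariski closed subset of $Y$, as claimed.

Finally, if $\HL_{\rm tr}=\varnothing$, then $K=\varnothing$. Moreover $X$ dominates no nonzero quotient $\mc A_V$, since the fibers over general torsion points would be transverse. So $\HL$ is algebraic. If $\HL_{\rm tr}\ne\varnothing$, then $\HL$ is Zariski dense by Theorem \ref{likely}, and is not equal to $X$.
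\end{proof}

\appendix
\section{Mumford--Tate domains and monodromy}\label{app}

\noindent\textbf{(A1)} Let $\bM$ be a subdatum. At each point of $D_\bM$, the algebra $\mf m$ is a mixed Hodge substructure of $\mf g$, and $\bM_u=\bM\cap\bU$. The set $\{h\in D:\MT_h\subset\bM\}$ is closed analytic, and $D_\bM$ is one of its connected components. The domain $D_\bM$ is open in $\cD_\bM$. The irreducible components of $\varphi^{-1}(D_\bM)$ have closed algebraic images in $X$. See \cite[\S6]{BBKT}, \cite[Appendix A]{C} and \cite[\S\S2--4]{Kh}.

We note two consequences. First, replacing $\bM$ by the Mumford--Tate group of a very general point of $D_\bM$ gives a reduced subdatum. It has the same domain, and hence the same numbers $c(\bM\bN)$. Second, let $\bM_1\subsetneq\bM$ be subdata with $D_{\bM_1}\subset D_\bM$ and $\bM$ reduced. Then $D_{\bM_1}$ is a proper closed analytic subset of $D_\bM$, so $c(\bM_1)>c(\bM)$. In particular $c(\bM_1)>0$ for every proper subdatum $\bM_1$.

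\medskip
\noindent\textbf{(A2)} Let $Y\subset X$ be irreducible. By Andr\'e \cite{A}, $\bP_Y$ is normal in $\bG_Y$ and its radical is unipotent. The image $\varphi(\wt Y)$ lies in one $\bP_Y(\CC)$-orbit. For a normal subgroup $\bN$, the map $\varphi_\bN$ is constant on $\wt Y$ if and only if $\bP_Y\subset\bN$. The components of the fibers of $\varphi_\bN$ have algebraic images in $X$. See \cite[Appendix A]{C} and \cite[\S6]{BBKT}. The variations attached to representations of $\bG/\bP$ are constant, so $\MT_{\varphi(x)}\cdot\bP=\bG$ for every $x\in\wt X$.

\medskip
\noindent\textbf{(A3)} For every $h\in D$ we have $D=\bG(\RR)^+\bU_2(\CC)h$. Indeed, $\bU/\bU_2$ is a vector group carrying a Hodge structure $V$ of weight $-1$, and $V_\CC=V_\RR\oplus F^0$. So $\bU(\CC)=\bU(\RR)\bU_2(\CC)\exp(F^0\mf u_\CC)$, and the last factor fixes $h$. By real approximation \cite[Theorem 7.7]{PR}, $\bG(\QQ)^+$ is dense in $\bG(\RR)^+$.

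\medskip
\noindent\textbf{(A4)} A rational representation of $\bG_Y$ is a subquotient of a sum of tensor constructions on a fiber of $\mc H_\QQ$. It therefore defines an admissible variation on a finite \'etale cover of $Y^{sm}$, and on $X$ itself when $Y=X$.

On a smooth connected variety $S$, admissible extensions of $\QQ(0)$ by $\QQ(1)$ are classified by $\mc O(S)^\times\otimes\QQ$. The Kummer variation of a unit $u$ has period $(2\pi i)^{-1}\log u$. For an abelian variety $\mc A$, admissible extensions of $\QQ(0)$ by the constant variation $H_1(\mc A,\QQ)$ are classified by $\mathrm{Mor}(S,\mc A)\otimes\QQ$. In both cases the extension splits exactly at the points where the morphism takes a torsion value. These are cases of the Hodge description of $1$-motives \cite[\S10]{Del}, \cite{A}.

\end{document}
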